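\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tsep}{t_{\mathrm{sep}}}

\title{On the mixing time of a distance-regular graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{distance-regular graph, random walk, cutoff, mixing time, spectral gap}

\begin{document}

\begin{abstract}
A sequence of random walks has cutoff if the distance to equilibrium falls from almost one to almost zero within a negligible fraction of the mixing time. For distance-regular graphs this has been established family by family. We prove that the simple random walk has cutoff on every sequence of distance-regular graphs of valency at least three whose diameter \( d \) tends to infinity, and we express the cutoff time through the intersection array. The main step is to show that the mixing time is at least \( (1/2 - o(1)) \log d \) times the relaxation time, where the constant \( 1/2 \) is best possible. As a corollary, the continuous-time walk has cutoff, in total variation or in separation, if and only if \( d \to \infty \). The argument starts from the expansion bound of Pyber and Skresanov and uses no classification results.
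\end{abstract}

\maketitle

\section{Introduction}

Let \( G \) be a connected regular graph on \( n \) vertices and let \( X_0, X_1, \dots \) be the simple random walk on \( G \). Write \( \Delta(t) \) for the total variation distance between the law of \( X_t \) and the uniform distribution, maximized over the starting vertex. If \( G \) is bipartite, we use the uniform distribution on the colour class containing \( X_t \). The mixing time \( \tmix(\epsilon) \) is the least \( t \) with \( \Delta(t) \leq \epsilon \). A sequence of walks has \emph{cutoff} if \( \tmix(\epsilon)/\tmix(1-\epsilon) \to 1 \) for all \( 0 < \epsilon < 1 \). The same definitions apply to the lazy walk, which stays put with probability \( 1/2 \), and to the continuous-time walk \( Y_t \) of rate one; for these the target is always uniform on all vertices. Replacing total variation by the separation \( \max_y (1 - n\Prob(Y_t = y)) \) gives the times \( \tsep(\epsilon) \) and the notion of separation cutoff.

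Some of the first examples of cutoff were distance-regular graphs: the hypercubes, see~\cite{dgm}, and the Johnson graphs, treated by Diaconis and Shahshahani~\cite{ds}. D'Aristotile~\cite{daristotile} dealt with the Grassmann graphs and Belsley~\cite{belsley} with the non-bipartite \( q \)-analogue families of unbounded diameter. All these works use explicit formulas for the parameters of a given family. Polygons, on the other hand, have no cutoff.

In a distance-regular graph the distance of the walk from its starting point is a birth-and-death chain. The theorems of Diaconis and Saloff-Coste and of Ding, Lubetzky and Peres on such chains therefore give the following criteria. Here \( 1 = \beta_0 > \beta_1 > \dots > \beta_d \) are the distinct eigenvalues of the transition matrix and \( \lambda = 1 - \beta_1 \) is the spectral gap.

\begin{proposition}[\cite{dsc, dlp}]\label{criteria}
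The continuous-time walks on a sequence of distance-regular graphs have separation cutoff if and only if \( \sum_{j \geq 1} \lambda/(1-\beta_j) \to \infty \). They have total variation cutoff if and only if \( \lambda \, \tmix(1/4) \to \infty \).
\end{proposition}

Together with the known examples, this leads one to expect that polygons are the only obstruction.
\medskip

\noindent\textbf{Conjecture.} (cf.\ Diaconis and Saloff-Coste~\cite{dsc}) \emph{The random walk has cutoff on every sequence of distance-regular graphs of valency at least three with diameter tending to infinity.}
\medskip

To our knowledge the conjecture has remained open. The difficulty is to verify the conditions of Proposition~\ref{criteria} when the eigenvalues are not known. The mixing time is at least of order \( d \), which suffices if \( \lambda d \to \infty \). But Hamming and Johnson graphs have \( \lambda \) of order \( 1/d \), and the general bound of Pyber and Skresanov~\cite{ps} is \( \lambda \geq 1/(8d^2) \).

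Our main result proves the conjecture, even for the walk without laziness. Let \( k \) be the valency, let \( k_i \) and \( n_i \) be the sizes of a sphere and of a ball of radius \( i \), and let \( b_i \) be the usual intersection numbers. Let \( m \) be the least integer with \( n_m \geq n/2 \), and put
\[ T = \sum_{i=0}^{m-1} \frac{k \, n_i}{k_i b_i}. \]
All logarithms are natural.

\begin{theorem}\label{main}
There is a universal constant \( d_0 \), and for each \( 0 < \epsilon < 1 \) a constant \( C_\epsilon \), such that the simple random walk on any distance-regular graph of valency at least three and diameter \( d \geq d_0 \) satisfies
\[ |\tmix(\epsilon) - T| \leq C_\epsilon \frac{T}{\sqrt{\log d}}. \]
\end{theorem}

We will also see that \( d/7 \leq T \leq 2d^2 \) for large \( d \). For the other versions of the walk we obtain the following.

\begin{corollary}\label{maincor}
After enlarging \( d_0 \) and \( C_\epsilon \), the following hold for distance-regular graphs of valency at least three.
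\begin{enumerate}
\item The estimate of Theorem~\ref{main} holds for the continuous-time walk, and it holds for the lazy walk with \( 2T \) in place of \( T \).
\item If \( d \geq d_0 \) and \( T' = \sum_{j \geq 1} 1/(1-\beta_j) \), then the continuous-time walk satisfies \( |\tsep(\epsilon) - T'| \leq C_\epsilon T'/\sqrt{\log d} \).
\item The continuous-time walks on a sequence of such graphs have cutoff, in total variation or in separation, if and only if \( d \to \infty \).
\end{enumerate}
\end{corollary}

What is new in the proof is the next inequality.

\begin{theorem}\label{product}
There is a universal constant \( C \) such that every distance-regular graph of valency at least three and diameter \( d \geq 2 \) satisfies
\[ \lambda T \geq \tfrac{1}{2} \log d - C \sqrt{\log d}. \]
\end{theorem}

The \( d \)-cube has \( \lambda = 2/d \) and continuous-time mixing time asymptotic to \( \frac14 d \log d \), see~\cite{dgm}, so the factor \( 1/2 \) cannot be increased. We do not claim that the error term in Theorem~\ref{main} is optimal; for the cube it can be lowered to order \( T/\log d \).

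Our starting point is the key observation of~\cite{ps}. The geodesic averaging by which Babai and Szegedy~\cite{szegedy} bounded the expansion of symmetric graphs needs no automorphisms, only the regularity of a coherent configuration. Applied to balls, it shows that the expected time to pass from one sphere to the next is at most \( 2d \) below the median radius. These passage times are nondecreasing, so they must be nearly constant between some radius \( j = d^{1-o(1)} \) and \( 2j \). On the corresponding time scale the second eigenfunction, evaluated along the walk, is sharply concentrated. In Proposition~\ref{boot} we show that in a coherent configuration concentration on one time scale forces concentration on all longer ones. A second moment argument then gives Theorem~\ref{product}.

Lower bounds from the mean and variance of an eigenfunction are due to Diaconis and Shahshahani~\cite{ds}, who expanded its square explicitly, and to Wilson~\cite{wilson}. We use only the nonnegativity of the coefficients in this expansion, that is, the Krein condition. The passage from Theorem~\ref{product} to Theorem~\ref{main} follows the hitting time method of Ding, Lubetzky and Peres~\cite{dlp} and of Basu, Hermon and Peres~\cite{bhp}. We give it in full because our walk is not lazy and may be periodic.

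Cutoff is known for a few other classes of graphs defined by a general property, notably for Ramanujan graphs of fixed degree~\cite{lp} and, under a quantitative strengthening of the condition \( \lambda \tmix \to \infty \), for chains of nonnegative curvature~\cite{salez}. We assume nothing about curvature or the spectrum. Nor do we need the solution of the Bannai--Ito conjecture~\cite{bdkm}.

Section~\ref{prel} collects facts on intersection numbers (Subsection~\ref{pDrg}), coherent configurations (Subsection~\ref{pCC}) and the distance chain (Subsection~\ref{pChain}). Theorem~\ref{product} is proved in Section~\ref{sProduct}. Theorem~\ref{main} and Corollary~\ref{maincor} are deduced in Section~\ref{sMain}.

\section{Preliminaries}\label{prel}

\subsection{Distance-regular graphs}\label{pDrg}

A connected graph \( G \) of diameter \( d \) is \emph{distance-regular} if there are numbers \( c_i, a_i, b_i \) such that, whenever \( d(x,y) = i \), the vertex \( y \) has exactly \( c_i \), \( a_i \) and \( b_i \) neighbors at distance \( i-1 \), \( i \) and \( i+1 \) from \( x \), respectively. We always assume that the valency \( k = b_0 \) is at least three. The following facts are standard~\cite[Section~4.1]{bcn}. The \( b_i \) are nonincreasing, the \( c_i \) are nondecreasing, and
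\begin{equation}\label{basic}
k_{i+1} c_{i+1} = k_i b_i, \qquad c_j \leq b_i \ \text{ if } i + j \leq d.
\end{equation}
We need three further results on these numbers.

\begin{proposition}[Bang, Hiraki and Koolen~\cite{bhk}]\label{bhk}
If \( d \geq 3j \) and \( c_j > 1 \), then \( c_{2j} > c_j \).
\end{proposition}

\begin{proposition}[Ivanov~\cite{ivanov}, see {\cite[Section~5.9]{bcn}}]\label{ivanov}
Let \( 2 \leq r \leq r + s \leq d-1 \). If
\( (c_{r-1}, a_{r-1}, b_{r-1}) \neq (c_r, a_r, b_r) = (c_{r+s}, a_{r+s}, b_{r+s}) \), then \( s \leq r \).
\end{proposition}

\begin{lemma}[Koolen~\cite{koolen}]\label{koolen}
If \( c_l > c_{l-1} \) and \( 0 < j < l \), then \( c_l \geq c_j + c_{l-j} \).
\end{lemma}
\begin{proof}
Let \( d(x,y) = l \). Consider the \( c_l \) neighbors \( x' \) of \( x \) that are closer to \( y \) and the \( c_l \) neighbors \( y' \) of \( y \) that are closer to \( x \). Join \( x' \) to \( y' \) if \( d(x',y') > l-2 \). This bipartite graph is regular of degree \( c_l - c_{l-1} > 0 \), so it has a perfect matching. Choose \( z \) with \( d(x,z) = j \) and \( d(z,y) = l-j \). The \( c_j \) neighbors of \( x \) closer to \( z \) and the \( c_{l-j} \) neighbors of \( y \) closer to \( z \) form an independent set in it, and the inequality follows.
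\end{proof}

Together these results show that spheres grow exponentially up to a radius proportional to the diameter. Estimates of this kind underlie the logarithmic diameter bounds in~\cite{pyber, bhk}.

\begin{lemma}\label{growth}
If \( 0 \leq i \leq d/6 - 1 \), then \( b_i \geq 2c_{i+1} \).
\end{lemma}
\begin{proof}
Put \( j = i+1 \), and suppose first that \( c_j > 1 \). Proposition~\ref{bhk}, applied to \( 2j \), gives an \( l \) with \( 2j < l \leq 4j \) and \( c_l > c_{l-1} \). By~(\ref{basic}) and Lemma~\ref{koolen} we have \( b_i \geq c_l \geq c_j + c_{l-j} \geq 2c_j \).

If \( c_j = 1 \), we only have to exclude \( b_i = 1 \). In that case let \( r \) be the least index with \( b_r = 1 \), so \( 1 \leq r \leq i \). By~(\ref{basic}), \( (c_l, a_l, b_l) = (1, k-2, 1) \) for \( r \leq l \leq d-r \). If \( r \geq 2 \), Proposition~\ref{ivanov} gives \( d \leq 3r \), which is false. If \( r = 1 \), take a geodesic \( x, y, z \). Since \( b_1 = 1 \), the other \( k-2 \) neighbors of \( y \) are adjacent to both \( x \) and \( z \). Hence \( c_2 \geq k-1 \geq 2 \), whereas \( c_2 = 1 \).
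\end{proof}

\subsection{Coherent configurations and random walks}\label{pCC}

A \emph{homogeneous coherent configuration} on a set \( V \) of size \( n \) is a partition of \( V \times V \) into relations, one of which is the diagonal, such that the linear span of their adjacency matrices is closed under transposition and matrix multiplication. This span is the \emph{adjacency algebra}. It is also closed under the entrywise product \( \circ \), and each of its matrices has constant diagonal. The distance relations of a distance-regular graph form such a configuration.

Throughout this subsection \( G \) is a connected symmetric relation of a homogeneous coherent configuration, viewed as a graph of valency \( k \) and diameter \( d \). We write \( P \) for its transition matrix, \( \lambda \) for the spectral gap, and \( X_t \) for the simple random walk started at a vertex \( x \).

\begin{proposition}[Pyber and Skresanov {\cite[Propositions~2.8 and~2.9]{ps}}]\label{expand}
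At least \( k|S|/(2d) \) edges of \( G \) leave any set \( S \) of at most \( n/2 \) vertices. If \( G \) is distance-regular, then \( \lambda \geq 1/(8d^2) \).
\end{proposition}

We recall the idea. Let every ordered pair of vertices spread a unit weight evenly over its geodesics. By coherence all \( nk \) directed edges receive the same weight, which is therefore at most \( nd/k \). The edges leaving \( S \) must carry a total weight of at least \( |S|(n - |S|) \). The bound on \( \lambda \) then follows from Cheeger's inequality.

For an eigenvalue \( \gamma \) of \( P \), let \( E_\gamma \) be the orthogonal projection onto its eigenspace. It is a polynomial in \( P \), so it lies in the adjacency algebra. Fix an eigenvalue \( \beta \), of multiplicity \( f \), and put \( U = (n/f) E_\beta \). This matrix is positive semidefinite with unit diagonal, so its entries lie in \( [-1,1] \). We have
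\[ \E \, U(x, X_t) = (P^t U)(x,x) = \beta^t. \]
As \( U \) is constant on the edges of \( G \), its value there is \( \beta \). The next lemma is a form of the Krein condition.

\begin{lemma}\label{krein}
There is a probability measure \( q \) on the spectrum of \( P \) such that \( q(1) = 1/f \) and \( \E \, U(x,X_t)^2 = \sum_\gamma q(\gamma) \gamma^t \) for all \( t \geq 0 \).
\end{lemma}
\begin{proof}
Put \( q(\gamma) = \frac1n \tr (E_\gamma (U \circ U)) \). By the Schur product theorem \( U \circ U \) is positive semidefinite, so \( q(\gamma) \geq 0 \). The matrix \( P^t (U \circ U) \) has constant diagonal, hence
\[ \E \, U(x,X_t)^2 = (P^t (U \circ U))(x,x) = \tfrac1n \tr (P^t (U \circ U)) = \sum_\gamma q(\gamma)\gamma^t. \]
Taking \( t = 0 \) shows that \( q \) has mass one. Finally, \( q(1) = n^{-2} \tr U^2 = 1/f \).
\end{proof}

A first consequence is that negative eigenvalues cannot slow the walk down by much.

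\begin{lemma}\label{absgap}
Every eigenvalue \( \beta \neq \pm 1 \) of \( P \) satisfies \( \beta^2 \leq 1 - \lambda/2 \).
\end{lemma}
\begin{proof}
If \( f = 1 \), then \( U \) has rank one and unit diagonal, so all its entries, including \( \beta \), are \( \pm 1 \). Thus \( f \geq 2 \). Lemma~\ref{krein} with \( t = 1 \) gives
\( \beta^2 \leq 1 - (1 - q(1))\lambda \leq 1 - \lambda/2 \).
\end{proof}

The second consequence lets us control the variance at all times by looking at only two.

\begin{proposition}\label{boot}
Suppose that \( 0 < \beta < 1 \), and let \( v(t) = \Var U(x, X_t) \). For an integer \( s \geq 1 \) put
\[ \delta = \frac{2 \max \{ v(s),\, v(2s) \}}{(1 - \beta^{2s})^2}. \]
Then \( 1/f \leq \delta \), and \( v(Ns) \leq \delta \) for every integer \( N \geq 0 \).
\end{proposition}
\begin{proof}
Let \( Z = \gamma^s \), where \( \gamma \) is a random eigenvalue with law \( q \), and let \( z = \beta^{2s} \). Then \( |Z| \leq 1 \), and \( v(Ns) = \E Z^N - z^N \) by Lemma~\ref{krein}. In particular,
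\[ \E (Z - z) = v(s), \qquad \E (Z-z)^2 = v(2s) - 2z \, v(s) \leq v(2s). \]
Since \( Z = 1 \) with probability at least \( 1/f \), the second relation gives \( 1/f \leq \delta \). For \( N \geq 1 \) we have the identity
\[ Z^N - z^N = N z^{N-1} (Z - z) + (Z-z)^2 \sum_{l=0}^{N-2} (l+1) z^l Z^{N-2-l}. \]
Here \( N z^{N-1} \leq 1/(1-z) \), and the sum is at most \( 1/(1-z)^2 \). Taking expectations,
\[ v(Ns) \leq \frac{v(s)}{1-z} + \frac{v(2s)}{(1-z)^2} \leq \delta. \qedhere \]
\end{proof}

\subsection{The distance chain}\label{pChain}

From now on \( G \) is distance-regular. The process \( D_t = d(x, X_t) \) is a Markov chain on \( \{0, \dots, d\} \) started at \( 0 \). It moves from \( i \) to \( i-1 \), \( i \) and \( i+1 \) with probabilities \( c_i/k \), \( a_i/k \) and \( b_i/k \). Its transition matrix \( Q \) is reversible with respect to \( \pi_i = k_i/n \) and has eigenvalues \( \beta_0, \dots, \beta_d \). Given \( D_t \), the vertex \( X_t \) is uniform on the corresponding sphere around \( x \). Hence distances to equilibrium may be computed for \( D_t \), and they do not depend on \( x \). For every function \( \varphi \) on \( \{0, \dots, d\} \) we have the Poincar\'e inequality
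\begin{equation}\label{poincare}
\lambda \Var_\pi \varphi \leq \sum_{i<d} \frac{\pi_i b_i}{k} (\varphi_{i+1} - \varphi_i)^2.
\end{equation}

Let \( \tau_j \) be the first time at which \( D_t = j \). The expected time to pass from \( i \) to \( i+1 \) is
\[ h_i = \frac{k \, n_i}{k_i b_i}, \]
see~\cite[Section~2.5]{levin}. Thus \( \E \tau_j = h_0 + \dots + h_{j-1} \), and \( T = \E \tau_m \).

\begin{lemma}\label{passage}
The sequence \( h_i \) is nondecreasing, and \( 1 \leq h_i \leq 2d \) for \( i < m \). If \( 0 \leq i \leq d/6 - 1 \), then \( i < m \) and \( h_i \leq 2k/b_i \). In particular, \( d/7 \leq T \leq 2d^2 \) for large \( d \).
\end{lemma}
\begin{proof}
The ratios \( k_{i+1}/k_i = b_i/c_{i+1} \) are nonincreasing, so \( n_i/k_i \) is nondecreasing. Hence so is \( h_i \), and \( h_0 = 1 \). If \( i < m \), the ball of radius \( i \) has fewer than \( n/2 \) vertices and exactly \( k_i b_i \) edges leave it. Proposition~\ref{expand} gives \( h_i \leq 2d \).

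If \( i \leq d/6 - 1 \), then \( k_{l+1} \geq 2k_l \) for all \( l \leq i \) by Lemma~\ref{growth}. Thus \( n_i < 2k_i \leq k_{i+1} \), which yields both \( h_i \leq 2k/b_i \) and \( n_i < n/2 \). It follows that \( \lfloor d/6 \rfloor \leq m \leq T \leq 2dm \).
\end{proof}

The next estimate is well known, compare~\cite{dlp}.

\begin{lemma}\label{hitvar}
If \( j \leq m \), then \( \Var \tau_j \leq 2T/\lambda \).
\end{lemma}
\begin{proof}
Let \( \gamma_1, \dots, \gamma_j \) be the eigenvalues of the principal submatrix of \( Q \) on \( \{0, \dots, j-1\} \). The generating function of \( \tau_j \) is
\( \prod_l (1-\gamma_l) z/(1 - \gamma_l z) \), see~\cite{fill}. Therefore
\[ \E \tau_j = \sum_l \frac{1}{1-\gamma_l}, \qquad \Var \tau_j = \sum_l \frac{\gamma_l}{(1-\gamma_l)^2}. \]
The set \( \{0, \dots, j-1\} \) has measure less than \( 1/2 \), so every \( \varphi \) supported on it satisfies \( \Var_\pi \varphi \geq \frac12 \sum_i \pi_i \varphi_i^2 \). By~(\ref{poincare}) and the variational principle, \( 1 - \gamma_l \geq \lambda/2 \) for all \( l \). Hence \( \Var \tau_j \leq 2\E\tau_j/\lambda \leq 2T/\lambda \).
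\end{proof}

\section{Proof of Theorem~\ref{product}}\label{sProduct}

By increasing \( C \) we may take \( d \) to be larger than any given constant. All implied constants in this section are universal. We may also assume that
\begin{equation}\label{assume}
\lambda T \leq \log d,
\end{equation}
since otherwise there is nothing to prove. Then \( \lambda \leq 7 \log d / d \) by Lemma~\ref{passage}.

Put \( \beta = \beta_1 = 1 - \lambda \), and let \( U \) and \( f \) be as in Subsection~\ref{pCC}. We have \( U(x,y) = u_{d(x,y)} \) for a sequence \( u \) with
\[ u_0 = 1, \qquad |u_i| \leq 1, \qquad Qu = \beta u, \qquad \sum_i \pi_i u_i^2 = 1/f. \]
Let \( v(t) = \Var u_{D_t} \). We proceed in four steps.
\medskip

\textbf{Step 1: the choice of a scale.}
Put
\[ L = \lceil \sqrt{\log d} \, \rceil, \qquad j_0 = \left\lfloor \frac{d}{2^L (\log d)^2} \right\rfloor, \qquad K = (2d)^{1/L}. \]
Since \( 2^L j_0 \leq d/6 - 1 \), Lemma~\ref{passage} shows that \( h_{j_0}, h_{2j_0}, \dots, h_{2^L j_0} \) all lie between \( 1 \) and \( 2d \). So one of the \( L \) consecutive ratios is at most \( K \). In other words, there is a \( j \) with
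\begin{equation}\label{scale}
j_0 \leq j, \qquad 2j \leq d/(\log d)^2, \qquad h_{2j} \leq K h_j.
\end{equation}
Note that \( K/j \leq d^{-1} e^{O(\sqrt{\log d})} \). Define
\[ s = \lfloor j h_j / 30 \rfloor, \]
so that \( s \geq j h_j/31 \). As the \( h_i \) are nondecreasing, \( T \geq (m-j) h_j \geq d h_j/7 \). Now~(\ref{assume}) and~(\ref{scale}) give \( \lambda j h_j \leq 7/\log d \). In particular \( \lambda s \leq 1/2 \), and hence
\begin{equation}\label{gapS}
1 - \beta^{2s} \geq 1 - e^{-2\lambda s} \geq \lambda s.
\end{equation}

\textbf{Step 2: the walk rarely reaches distance \( 2j \) in time \( 2s \).}
If \( \tau_{2j} \leq 2s \), then at least \( j \) of the first \( 2s \) steps are upward steps from a state \( i \geq j \). Given the past, a step is of this kind with probability at most \( b_j/k \), and \( b_j/k \leq 2/h_j \) by Lemma~\ref{passage}. Therefore
\[ \Prob(\tau_{2j} \leq 2s) \leq \binom{2s}{j} \left( \frac{2}{h_j} \right)^j \leq \left( \frac{4es}{j h_j} \right)^j \leq 2^{-j}. \]
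We have \( j \geq \sqrt{d} \), and \( \lambda \geq 1/(8d^2) \) by Proposition~\ref{expand}. Thus
\begin{equation}\label{tail}
\Prob(\tau_{2j} \leq 2s) \leq \lambda^2.
\end{equation}

\textbf{Step 3: the variance is small.}
The equation \( Qu = \beta u \) reads
\[ b_i (u_i - u_{i+1}) - c_i (u_{i-1} - u_i) = k \lambda u_i. \]
Multiply by \( k_i \) and sum, using~(\ref{basic}). This gives
\( k_i b_i (u_i - u_{i+1}) = k\lambda \sum_{l \leq i} k_l u_l \), so
\[ |u_i - u_{i+1}| \leq \lambda h_i. \]
Let \( \sigma_i^2 \) be the variance of \( u_{D_{t+1}} \) given \( D_t = i \). We always have \( \sigma_i^2 \leq 1 \). For \( i \leq 2j \) we have \( c_i \leq b_i/2 \) and \( b_i h_i \leq 2k \) by Lemmas~\ref{growth} and~\ref{passage}, whence
\[ \sigma_i^2 \leq \frac{b_i + c_i}{k} \, \lambda^2 h_i^2 \leq 3\lambda^2 h_i \leq 3\lambda^2 K h_j. \]
The conditional mean of \( u_{D_{t+1}} \) is \( \beta u_{D_t} \), so \( v(t+1) = \beta^2 v(t) + \E \sigma_{D_t}^2 \). Using \( v(0) = 0 \) and~(\ref{tail}), we get for \( t \leq 2s \)
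\[ v(t) \leq 2s \, (3\lambda^2 K h_j + \lambda^2) \leq 8 \lambda^2 s K h_j \leq \frac{248 K}{j} (\lambda s)^2. \]
Set \( \delta = 500K/j \). By~(\ref{gapS}) and Proposition~\ref{boot},
\begin{equation}\label{small}
\sum_i \pi_i u_i^2 \leq \delta, \qquad v(Ns) \leq \delta \ \text{ for all } N \geq 0.
\end{equation}
Moreover, \( \log(1/\delta) \geq \log d - O(\sqrt{\log d}) \).
\medskip

\textbf{Step 4: the median is reached late.}
The set \( \{0, \dots, m\} \) has measure at least \( 1/2 \), so by~(\ref{small}) there is an \( r \leq m \) with \( |u_r| \leq \sqrt{2\delta} \). Let \( t \geq 0 \) be the largest multiple of \( s \) with
\[ \beta^t \geq \sqrt{\delta} \log d; \]
it exists because the right side is less than one. The process \( M_l = \beta^{-l} u_{D_l} \) is a martingale with \( M_0 = 1 \), and
\( \Var M_t = \beta^{-2t} v(t) \leq 1/(\log d)^2 \) by~(\ref{small}).

If \( \tau_m \leq t \), then \( \tau_r \leq t \), and
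\[ M_{\tau_r} \leq \beta^{-t} \sqrt{2\delta} \leq \frac{\sqrt{2}}{\log d} \leq \frac12. \]
Doob's maximal inequality for the submartingale \( (M_l - 1)^2 \) now gives \( \Prob(\tau_m \leq t) \leq 4/(\log d)^2 \). Consequently,
\begin{equation}\label{late}
T = \E \tau_m \geq \left( 1 - \frac{4}{(\log d)^2} \right) t.
\end{equation}

By the maximality of \( t \), and since \( -\log \beta \leq \lambda + \lambda^2 \),
\[ (1 + \lambda) \lambda (t + s) \geq \tfrac12 \log(1/\delta) - \log \log d. \]
Recall that \( \lambda s \leq 1/2 \) and \( \lambda \leq 7\log d/d \). Hence \( \lambda t \geq \frac12 \log d - O(\sqrt{\log d}) \), and~(\ref{late}) completes the proof of Theorem~\ref{product}. \qed

\section{Proof of Theorem~\ref{main} and Corollary~\ref{maincor}}\label{sMain}

We first bound \( \Delta(t) \) from both sides by hitting probabilities. The upper bound adapts the maximal function argument of~\cite{bhp}. For our purposes a telescoping sum can replace the maximal inequality used there.

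\begin{lemma}\label{upper}
For all integers \( t \geq 0 \) and \( w \geq 4/\lambda \) we have
\[ \Delta(t + w) \leq \Prob(\tau_m > t) + 3e^{-\lambda w/4}. \]
\end{lemma}
\begin{proof}
Let \( g \) be the indicator function of a subset of \( \{0, \dots, d\} \). Let \( \bar g \) be its orthogonal projection in \( L^2(\pi) \) onto the span of the eigenfunctions of \( Q \) with eigenvalues \( \pm 1 \). If \( G \) is not bipartite, \( \bar g \) is the mean of \( g \). If \( G \) is bipartite, \( \bar g_i \) is the mean of \( g \) over the states of the same parity as \( i \). Put \( \varphi = g - \bar g \), so \( |\varphi| \leq 1 \). In both cases \( \Delta(t+w) \) is the maximum of \( |(Q^{t+w} \varphi)_0| \) over all choices of \( g \).

Put \( \gamma = \sqrt{1 - \lambda/2} \). By Lemma~\ref{absgap}, \( \varphi \) is a combination of eigenfunctions with eigenvalues in \( [-\gamma, \gamma] \). For \( l \geq w \) the function \( y^l (1-y^2) \) is nondecreasing on \( [0, \gamma] \), because \( l(1-y^2) \geq 2 \) there. Hence the function
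\[ F = \sum_{l \geq w} |Q^l \varphi - Q^{l+2} \varphi| \]
satisfies
\[ \| F \|_{L^2(\pi)} \leq \sum_{l \geq w} \gamma^l (1 - \gamma^2) \leq 2\gamma^w \leq 2e^{-\lambda w/4}. \]
Since \( Q^l \varphi \to 0 \), telescoping shows that \( |Q^l \varphi| \leq F \) pointwise for every \( l \geq w \).

The set \( \{0, \dots, m\} \) has measure at least \( 1/2 \), so \( F_r \leq 3e^{-\lambda w/4} \) for some \( r \leq m \). If \( \tau_r \leq t \), then at least \( w \) steps remain between the times \( \tau_r \) and \( t+w \). The strong Markov property gives
\[ |(Q^{t+w}\varphi)_0| \leq F_r + \Prob(\tau_r > t), \]
and the lemma follows from \( \tau_r \leq \tau_m \).
\end{proof}

\begin{lemma}\label{lower}
Let \( 0 < \alpha < 1/2 \), and let \( l \leq m \) be the least integer with \( n_l \geq \alpha n \). Then \( \Delta(t) \geq \Prob(\tau_l > t) - 2\alpha \) for all \( t \), and \( \E \tau_l \geq T - 2/(\alpha\lambda) \).
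\end{lemma}
\begin{proof}
If \( \tau_l > t \), then \( X_t \) lies in the ball of radius \( l-1 \) around \( x \). This ball has fewer than \( \alpha n \) vertices, so its measure under the target distribution is at most \( 2\alpha \). This proves the first claim.

For the second we may assume that \( l < m \). Put \( R = \sum_{l \leq i < m} k/(\pi_i b_i) \), so that \( T - \E\tau_l \leq R \). Let \( \varphi \) be \( 0 \) on \( \{0, \dots, l\} \) and \( R \) on \( \{m, \dots, d\} \), with increments \( \varphi_{i+1} - \varphi_i = k/(\pi_i b_i) \) in between. Then \( \Var_\pi \varphi \geq \alpha R^2/2 \), while the right side of~(\ref{poincare}) equals \( R \). Thus \( R \leq 2/(\alpha\lambda) \).
\end{proof}

\noindent\emph{Proof of Theorem~\ref{main}.}
By Theorem~\ref{product} we can choose \( d_0 \) so that \( \lambda T \geq \frac13 \log d \geq 1 \) for \( d \geq d_0 \). Put \( W = \sqrt{T/\lambda} \). Then
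\[ \frac12 \leq \frac{1}{\lambda} \leq W \leq \frac{\sqrt{3}\, T}{\sqrt{\log d}}, \qquad T \leq 2W^2. \]
Let \( 0 < \alpha < 1/3 \), and let \( l \) be as in Lemma~\ref{lower}. By Lemmas~\ref{hitvar} and~\ref{lower} and Chebyshev's inequality, there is a constant \( B \) depending only on \( \alpha \) such that
\begin{equation}\label{window}
\Prob(\tau_m > T + BW) \leq \alpha, \qquad \Prob(\tau_l \leq T - BW) \leq \alpha.
\end{equation}
Lemma~\ref{lower} now gives \( \Delta(t) \geq 1 - 3\alpha \) for all \( t \leq T - BW \). Lemma~\ref{upper}, with \( w = \lceil (4/\lambda) \log(3/\alpha) \rceil \), gives
\begin{equation}\label{mixed}
\Delta(t) \leq 2\alpha \quad \text{for all } t \geq T + B'W,
\end{equation}
where \( B' \) also depends only on \( \alpha \). Choosing \( 3\alpha < \min\{\epsilon, 1-\epsilon\} \), we obtain \( |\tmix(\epsilon) - T| = O_\epsilon(W) \), as required. \qed
\medskip

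\noindent\emph{Proof of Corollary~\ref{maincor}.}
(1) Both walks have the form \( X_{N_t} \), where \( N_t \) is independent of the simple random walk. It is Poisson with mean \( t \) in continuous time, and binomial with parameters \( t \) and \( 1/2 \) for the lazy walk. The total variation distance at time \( t \) is at most
\[ \E \Delta(N_t) + \left| \Prob(N_t \text{ is even}) - \tfrac12 \right|, \]
where the last term is at most \( e^{-2t} \). By the argument of Lemma~\ref{lower}, it is at least \( \Prob(\tau_l > N_t) - \alpha \).

Let \( A \) be a large constant. If \( |\E N_t - T| = O(AW) \), then \( \Var N_t \leq \E N_t = O(AW^2) \). So with probability \( 1 - O(1/A) \) the variable \( N_t \) is within \( AW/2 \) of its mean. We apply this with \( \E N_t = T \pm AW \), up to rounding in the lazy case; if \( T - AW < 0 \), no lower bound is needed. The claim then follows from~(\ref{window}) and~(\ref{mixed}).

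(2) For an irreducible continuous-time birth-and-death chain started at an endpoint, the separation at time \( t \) equals \( \Prob(S > t) \), where \( S \) is a sum of independent exponential variables whose rates are the nonzero eigenvalues of minus the generator~\cite{dsc}. Here the rates are \( 1 - \beta_1, \dots, 1 - \beta_d \), so \( \E S = T' \) and \( \Var S \leq T'/\lambda \). Separation dominates total variation, so part~(1) gives \( \Prob(S > T/2) \geq 1/2 \) for large \( d \). Hence \( T' \geq T/4 \), and \( \Var S \leq 12\, T'^2/\log d \). It remains to apply Chebyshev's inequality.

(3) If \( d \to \infty \), both kinds of cutoff follow from (1) and (2). Otherwise we pass to a subsequence with constant \( d \). The function \( U(x, \cdot) \) for the eigenvalue \( \beta_1 \) is bounded by one in absolute value, has mean zero, and satisfies \( \E\, U(x, Y_t) = e^{-\lambda t} \). So both distances are at least \( e^{-\lambda t}/2 \). Both are at most \( \Prob(S > t) \leq d/(\lambda t) \). For either distance, the time needed to reach \( \epsilon \) is therefore at least \( \log(1/(2\epsilon))/\lambda \), while the time needed to reach \( 1/2 \) is at most \( 2d/\lambda \). For small fixed \( \epsilon \) the ratio of these times is at least two, so there is no cutoff. \qed

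\end{document}
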